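\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ox}{\otimes}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Abel maps and a Brill--Noether theorem for quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Brill--Noether dimension theorem for maps to quadrics. On a
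general curve of genus $g$, every component of the space of nondegenerate
maps of degree $d$ to a smooth quadric in $\IP^r$ has the expected
dimension $(r-1)(d-g+1)$. This holds for all $g$, $r$ and $d$, in any
characteristic other than $2$. It answers two questions of Lian, and gives
the dimension predicted by the strong maximal rank conjecture for quadrics
throughout the injective range. The proof combines the positivity of the
Abel map with a count of transcendence degrees along a limit linear series.
\end{abstract}

\maketitle

\section{Introduction}

The Brill--Noether theorem \cite{gh} says that nondegenerate maps from a
general curve to projective space move in families of exactly the dimension
predicted by Riemann--Roch. Limit linear series \cite{eh2} are the standard
tool for statements of this kind, and Esteves and Osserman \cite{eo} related
them to degenerations of linear subspaces in the fibers of the Abel map.
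Several of the main applications of the theory turn on a nonlinear question:
which linear series on a general curve have image lying on a quadric? For a
\emph{general} series the answer is given by the maximal rank theorem
\cite{jp,la}. Aprodu and Farkas \cite{af} conjectured that the series with
exceptional behavior form a locus of the expected dimension. Two cases of
this strong maximal rank conjecture, $(g,r,d)=(22,6,25)$ and $(23,6,26)$,
were proved in \cite{fjp,lotz}. They underlie the theorem of Farkas, Jensen
and Payne that the moduli spaces of curves of genus $22$ and $23$ are of
general type.

For $r\leq3$, maps to a smooth quadric in $\IP^r$ are described by pencils.
For larger $r$, nonexistence is also known for $d\leq g+1$, by Teixidor i
Bigas \cite{te}, and in some further cases, including $r=4$ and $d=g+2$ with
$g\geq11$ odd \cite{bf}; see \cite{ro} for a survey. Robu \cite{ro} and Lian
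\cite{li} recently constructed components of the expected dimension, and
Lian determined exactly when an unobstructed nondegenerate map exists. He
left two questions open \cite[\S1.1]{li}: whether his numerical condition
remains necessary for obstructed maps, and whether \emph{every} component
has the expected dimension.

We answer both questions affirmatively. The basic object is the projective
variety $R^r_d(C)$ of quadratic relations of rank at most $r+1$ on line
bundles of degree $d$ with at least $r+1$ sections. We show in Theorem
\ref{main} that if $C$ is general of genus $g$, then
$$\dim R^r_d(C)\leq (r-1)(d-g)-\binom r2-1.$$
We deduce in Theorem \ref{thm:maps} that the space of nondegenerate maps of
degree $d$ from $C$ to a smooth quadric in $\IP^r$ is a local complete
intersection of pure dimension $(r-1)(d-g+1)$, whenever it is nonempty. The
line bundles may be special or not, and the series need not be complete. In
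Corollary \ref{cor:smrc} we obtain the dimension statement of the strong
maximal rank conjecture for quadrics whenever $\binom{r+2}2\leq 2d-g+1$. The
case in which the bound above is negative is a conjecture of Farkas and
Ortega \cite[Conjecture 2.2]{fo}. We do not prove the strong maximal rank
conjecture in the opposite range; see Section \ref{sec:examples}.

We do not construct a space of limit linear series on quadrics, and we need
no smoothing theorem. The ample divisor on the symmetric product that
measures the fibers of the Abel map in \cite{eo} lets us trade each
dimension of $R^r_d(C)$ for one condition on the Taylor expansion of a
relation at a point. This leaves a single relation, which we follow along a
chain of elliptic curves. At each node we record a vanishing sequence, the
order of the relation, and the transcendence degree of its initial form. One
numerical function of these data is monotone through the whole process, and
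its boundary values give the bound.

Finally, several ingredients have a history. The ampleness we use is that
exploited by Fulton and Lazarsfeld \cite{fl}. Following the order of a
tensor along a chain is the method of Eisenbud and Harris \cite{eh1},
carried over to elliptic chains by Welters \cite{we} and to symmetric
tensors by Teixidor i Bigas \cite{te}. Counting products of sections of a
given order against the components of the chain is basic to
\cite{jp,fjp,lotz}, and \cite{lotz} also makes use of varying the marked
points on the elliptic components. What we add is the reduction to a single
relation, the count of transcendence degrees, and the function of Lemma
\ref{lem:phi}. Together they remove the need to classify degenerate limit
series.

\section{Quadratic relations}

We work over an algebraically closed field $k$ of characteristic not $2$.
Fix integers $g\geq1$, $r\geq2$ and $d$, and set
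$$\delta:=d-g,\qquad \eps:=(r-1)\delta-\binom r2-1.$$
With $\rho:=g-(r+1)(r-\delta)$ the Brill--Noether number, we have
\begin{equation}\label{eq:eps}
\eps=\rho-1+\binom{r+2}2-(2d-g+1).
\end{equation}

Let $C$ be a smooth connected projective curve over an algebraically closed
extension of $k$, and $L$ a line bundle on $C$. We identify $S^2H^0(L)$ with
the symmetric sections of $L\boxtimes L$ on $C\times C$, writing
$s\cdot s':=\frac12(s\ox s'+s'\ox s)$. The multiplication map
$S^2H^0(L)\to H^0(L^2)$ is then restriction to the diagonal.

\begin{defn}
A \emph{relation} on $L$ is a nonzero element $q$ of the kernel of the
multiplication map. Its \emph{rank} is the least dimension of a subspace
$V\subseteq H^0(L)$ with $q\in S^2V$. We denote by $R^r_d(C)$ the set of
pairs $(L,[q])$, where $L\in\Pic^d(C)$ has $h^0(L)\geq r+1$, and $[q]$ is a
relation on $L$ of rank at most $r+1$, taken up to scalars.
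\end{defn}

By a \emph{pair} of integers we always mean an unordered pair $\{a,b\}$,
with $a=b$ allowed. Distinct pairs with the same sum are disjoint. If
$A\subset\Z$ is bounded below, we let $n_\sigma(A)$ be the number of pairs
in $A$ with sum $\sigma$.

Choose a point $P\in C$, a local parameter $x$ and a trivialization of $L$
near $P$, and expand a relation $q$ as a power series in $x_1,x_2$. The
least total degree $\sigma$ that occurs is the \emph{order} of $q$ at $P$.
The part of that degree is the \emph{initial form}
$$\sum_{a\leq b,\ a+b=\sigma}c_{\{a,b\}}\,
\tfrac12\bigl(x_1^ax_2^b+x_1^bx_2^a\bigr).$$
Up to a scalar it is independent of the choices. We call the $c_{\{a,b\}}$
its \emph{coefficients}, and the pairs with $c_{\{a,b\}}\neq0$ its
\emph{terms}. Since $q$ vanishes on the diagonal,
\begin{equation}\label{eq:sum}
\sum c_{\{a,b\}}=0.
\end{equation}
In particular there are at least two terms.

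Suppose $q=\sum_{j\leq l}q_{jl}\,s_j\cdot s_l$, where the $s_j$ have
distinct orders $a_j$ at $P$. Then $\sigma$ is the least $a_j+a_l$ with
$q_{jl}\neq0$, and the coefficient of a term $\{a_j,a_l\}$ is $q_{jl}$ times
the leading coefficient of $s_js_l$. Hence if $q\in S^2V$, every term is a
pair in the vanishing sequence of $V$.

For finite sets $A,B\subset\Z$ of the same size, write $B\geq A$ if some
bijection $A\to B$ decreases no element. It is equivalent to ask this of the
order-preserving bijection. If $m\in A$ and $m-1\notin A$, we say that
$(A\smallsetminus\{m\})\cup\{m-1\}$ is obtained from $A$ by \emph{lowering}
$m$. If $B\geq A$, then $A$ is obtained from $B$ by finitely many lowerings.

The following definition records all that we will retain about a relation.

\begin{defn}\label{defn:moves}
A \emph{state} is a triple $(A,\sigma,\theta)$, where $A$ is a set of $r+1$
integers and $\sigma,\theta$ are integers with
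$0\leq\theta\leq n_\sigma(A)-2$.

Consider a passage from a state $(A,\sigma,\theta)$ to a state
$(B,\sigma',\theta')$ in which either $\sigma'>\sigma$, or $\sigma'=\sigma$
and $\theta'\leq\theta$. It is \emph{strict} if
$(\sigma',\theta')\neq(\sigma,\theta)$. It is a \emph{rise} if $B\geq A$. It
is a \emph{drop} if there are a set $A'\geq A$ and an integer $m$ such that
\begin{enumerate}
\item $B$ is obtained from $A'$ by lowering $m$;
\item either the passage is strict, or $\sigma+1-m\in B\cup\{m\}$.
\end{enumerate}
A \emph{move} is a rise or a drop.
\end{defn}

\section{Abel maps}\label{sec:abel}

Let $C$ have genus $g$, and fix $P\in C$. Let $\L$ be the Poincar\'e bundle
on $C\times\Pic^d(C)$ that is trivial along $\{P\}\times\Pic^d(C)$. For $n$
large, the direct image $\E$ of $\L(nP)$ is a vector bundle on $\Pic^d(C)$.
The bundle $\IP(\E)$ of lines in $\E$ is the symmetric product $S^{d+n}(C)$,
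fibered by the Abel map. Evaluation at $P$ identifies $\O(1)$ with the line
bundle of the divisor $P+S^{d+n-1}(C)$, which is ample
\cite[Chapter VII, \S2]{acgh}. Thus $\E^*$ is ample. Tensor products of
ample bundles are ample in every characteristic \cite{ha,ba}, so $\O(1)$ is
ample on $\IP(\E\ox\E)$, and hence on $\IP(S^2\E)$.

The conditions that an element of $S^2H^0(L(nP))$ lie in $S^2H^0(L)$, vanish
on the diagonal and have rank at most $r+1$ are closed. So is the condition
$h^0(L)\geq r+1$. Therefore $R^r_d(C)$ is a closed subset of $\IP(S^2\E)$.
The construction works in families of pointed curves, so $\dim R^r_d(C)$ is
upper semicontinuous in $C$.

Let $\widetilde R$ be the projective variety of triples $(L,V,[q])$, where
$(L,V)$ is a $\mathfrak g^r_d$ on $C$ and $q\in S^2V$ is a relation. The
projection $\pi\colon\widetilde R\to R^r_d(C)$ is surjective. The
\emph{state at $P$} of such a triple is $(A,\sigma,\ell-2)$, where $A$ is
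the vanishing sequence of $V$, $\sigma$ is the order of $q$, and $\ell$ is
the number of terms of its initial form.

\begin{prop}\label{prop:cut}
Suppose $R^r_d(C)$ is nonempty of dimension $f$. Then there is a sequence of
$f$ strict rises that begins at a state $(A,\sigma,\theta)$ with
$A\subset\Z_{\geq0}$ and ends at the state at $P$ of a point of
$\widetilde R$.
\end{prop}

\begin{proof}
Let $T\subseteq\widetilde R$ be closed and irreducible. The state at $P$ and
the set of terms are constant on a dense open subset of $T$; we call these
the state and the terms of $T$. Under specialization, vanishing sequences
and orders can only increase, and if the order is unchanged then no new term
appears. So if $T'\subseteq T$ is closed and irreducible, the passage from
the state of $T$ to that of $T'$ is a rise.

Suppose $\dim\pi(T)>0$. Let $\sigma$ be the order in the state of $T$, and
let $M$ be a term of $T$. Every relation in $\pi(T)$ has order at least
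$\sigma$. Hence the coefficient of $M$ in its part of degree $\sigma$
depends only on the parameter $x$ and a basis of the fiber $L|_P$, and it is
linear in the relation. As $\L$ is trivial along $P$, this coefficient is a
nonzero section of $\O(1)$ on $\pi(T)$. By ampleness its zero locus is
nonempty, of pure codimension one. Choose a closed irreducible
$T'\subset T$ mapping onto a component of this locus. On $T'$ either the
order is larger, or it is the same and the term $M$ has disappeared. So the
rise from $T$ to $T'$ is strict.

Begin with $T$ such that $\dim\pi(T)=f$, and repeat this step $f$ times.
\end{proof}

\section{Limit linear series}\label{sec:lls}

Fix an elliptic curve $E$ over $k$, ordinary if the characteristic is
positive, so that $E$ has points of every finite order. Let $\Omega$ be an
algebraic closure of $k(E^g)$, and let $\tau_1,\dots,\tau_g\in E(\Omega)$ be
the coordinates of the generic point of $E^g$. Set
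$k_i:=k(\tau_1,\dots,\tau_i)$, with $k_0=k$. No $\tau_i$ is torsion.

Let $E_1,\dots,E_g$ be copies of $E_\Omega$, and form a chain by gluing
$\tau_i\in E_i$ to $0\in E_{i+1}$ for $i<g$. Choose a regular smoothing of
this chain over $\Omega[[t]]$, with a section $P$ through $0\in E_1$.
Throughout this section, $C$ is the geometric generic fiber and $(L,V,[q])$
is a point of $\widetilde R$.

We recall the construction of the limit linear series \cite{eh2}. After a
finite base change and a minimal resolution, we may assume that $(L,V,q)$ is
defined on the generic fiber of a regular family $\X$, over a ring that we
again call $\Omega[[t]]$. The special fiber is now the chain above with
chains of smooth rational curves inserted at the nodes. Each component $Y$
has a left point $P_Y$ and a right point $P'_Y$, which on $E_i$ are $0$ and
$\tau_i$.

For each $Y$, let $\L_Y$ be an extension of $L$ having degree $d$ on $Y$ and
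degree $0$ on the other components, and set $\V_Y:=V\cap H^0(\X,\L_Y)$.
Restriction identifies $\V_Y/t\V_Y$ with an $(r+1)$-dimensional space
$V_Y\subseteq H^0(Y,\L_Y|_Y)$. Scale $q$ to be a primitive element of
$S^2\V_Y$. Its reduction is a relation $q_Y\in S^2V_Y$.

\begin{defn}\label{defn:limit-states}
Let $i$ be the number of elliptic components preceding $Y$. The \emph{state
at $P_Y$} is $(A,\sigma,\theta)$, where
$$A:=\{\ord_{P_Y}s-i \mid 0\neq s\in V_Y\},\qquad
\sigma:=\ord_{P_Y}q_Y-2i,$$
and $\theta$ is the transcendence degree over $k_i$ of the field generated
by the ratios of the nonzero coefficients of the initial form of $q_Y$ at
$P_Y$.

Now let $i$ be the number of elliptic components up to and including $Y$.
The \emph{state at $P'_Y$} is $(B,\sigma',\theta')$, where
$$B:=\{d-\ord_{P'_Y}s-i \mid 0\neq s\in V_Y\},\qquad
\sigma':=2d-\ord_{P'_Y}q_Y-2i,$$
and $\theta'$ is the transcendence degree over $k_i$ defined in the same way
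by the initial form at $P'_Y$.
\end{defn}

These are states, because of \eqref{eq:sum}. From now on we label the terms
of the two initial forms by the corresponding pairs in $A$ and in $B$.

\begin{lemma}\label{lem:node}
The passage from the state of $(L,V,[q])$ at $P$ to the state at $P_{E_1}$
is a rise. If $Z$ is the component following $Y$, then the passage from the
state at $P'_Y$ to the state at $P_Z$ is a rise.
\end{lemma}

\begin{proof}
Along the section $P$, vanishing sequences and orders can only increase
under reduction. If the order of $q$ is unchanged, then its initial form,
with $\ell$ terms, reduces to that of $q_{E_1}$. The latter has at most
$\ell$ terms, so its transcendence degree is at most $\ell-2$ by
\eqref{eq:sum}. This proves the first statement.

For the second, note that the integer $i$ is the same on both sides of the
node. The inequality between the two sets is the compatibility condition for
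limit linear series \cite{eh2}. To compare the relations, write the complete
local ring at the node as $\Omega[[x,y]]$, with $t=xy$, $Y=\{x=0\}$ and
$Z=\{y=0\}$. We may take $\L_Y=\L_Z(dZ')$, where $Z'$ is the union of $Z$
and all later components. In a local generator of $\L_Z$, an element of $V$
has a unique expansion $\sum_{a\in\Z}c_ax^a$ with $c_a\in\Omega((t))$. In
the corresponding generator of $\L_Y$ its expansion is
$\sum t^ac_ay^{d-a}$.

Scale $q$ to be primitive in $S^2\V_Z$, and let $t^{-\nu}q$ be primitive in
$S^2\V_Y$. Their expansions are
$$\sum c_{ab}\,x_1^ax_2^b\qquad\text{and}\qquad
\sum t^{a+b-\nu}c_{ab}\,y_1^{d-a}y_2^{d-b}.$$
Both have coefficients in $\Omega[[t]]$, and they reduce to $q_Z$ and $q_Y$
respectively. So an index $(a,b)$ occurring in $q_Z$ has $a+b\geq\nu$, and
an index occurring in $q_Y$ has $a+b\leq\nu$. Hence
$$\ord_{P_Z}q_Z\geq\nu\geq 2d-\ord_{P'_Y}q_Y.$$
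If the outer terms are equal, then both initial forms are given by the
reductions of the $c_{ab}$ with $a+b=\nu$, and the two transcendence degrees
agree.
\end{proof}

To cross an elliptic component we need some functions on $E\times E$. Write
$(z,\tau)$ for a point of $E\times E$. For $a\in\Z$ let $D_a$ be the divisor
$z+a\tau=0$, and for a pair $M=\{a,b\}$ set
$$\Delta_M:=D_{a-1}+D_{b-1}-D_a-D_b.$$
Let $N=\{a',b'\}$ be another pair with the same sum. For $(z,\tau)$ off the
divisors occurring in $\Delta_M$ and $\Delta_N$, let $h$ be a function on
$E$ with divisor
$$[z+a\tau]+[z+b\tau]-[z+a'\tau]-[z+b'\tau],$$
and set $f_{M/N}(z,\tau):=h(\tau)/h(0)$. By the seesaw principle $h$ may be
chosen in families, locally on $E\times E$. Thus $f_{M/N}$ is a rational
function defined over $k$, and its divisor is $\Delta_M-\Delta_N$.

\begin{lemma}\label{lem:indep}
Let $\M$ be a finite set of pairs with sum $\sigma$, let $N\in\M$, and set
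$$F:=\sum_{M\in\M}\gamma_Mf_{M/N},\qquad\text{with all }
\gamma_M\in\Omega^*.$$
\begin{enumerate}
\item If $\tau\in E(\Omega)$ is not torsion, then $z\mapsto F(z,\tau)$ is
not identically zero.
\item Let $m$ be an integer with $\sigma\neq2m-1$, such that no pair in $\M$
contains $m$ or $m-1$. Then $\tau\mapsto F((1-m)\tau,\tau)$ is not
identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\M=\{N\}$ there is nothing to prove. Otherwise let $M=\{a,b\}$, with
$a<b$, be the outermost pair of $\M$. Then $b-a\geq2$, and the entries of
the other pairs lie strictly between $a$ and $b$. It suffices to find a
point of the curve in question that lies on $D_a$ or $D_b$, but not on
$D_{a-1}$, and not on $D_c$ for any $c$ that equals $b-1$ or is an entry of
another pair. At such a point $f_{M/N}$ has strictly smaller order than
every other summand of $F$.

In (1), take $z=-b\tau$.

In (2), the divisor $D_c$ meets the curve where $(c+1-m)\tau=0$. Set
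$\alpha:=a+1-m$ and $\beta:=b+1-m$. By hypothesis neither is $0$ or $1$, and
$\alpha+\beta\neq1$. Since $\beta-\alpha\geq2$, the number
$n:=\max(|\alpha|,|\beta|)$ is at least $2$. Take $\tau$ of exact order $n$;
the corresponding point lies on $D_a$ or $D_b$. For each $c$ as above,
$c+1-m$ is nonzero and lies strictly between $\alpha$ and $\beta$, so it is
not divisible by $n$. Finally, if $\alpha+\beta\geq2$ then
$0<|\alpha-1|<n$, and if $\alpha+\beta\leq0$ then $\alpha-1=-n-1$. In either
case $n$ does not divide $\alpha-1$, so the point is not on $D_{a-1}$.
\end{proof}

\begin{lemma}\label{lem:component}
For every component $Y$, the passage from the state $(A,\sigma,\theta)$ at
$P_Y$ to the state $(B,\sigma',\theta')$ at $P'_Y$ is a move.
\end{lemma}

\begin{proof}
Choose a basis $s_0,\dots,s_r$ of $V_Y$ having distinct orders at $P_Y$ and
also at $P'_Y$. Let $a_j\in A$ and $b_j\in B$ be the elements given by
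$s_j$; they need not be increasing in $j$. Write
$q_Y=\sum q_{jl}\,s_j\cdot s_l$, and say that $s_j\cdot s_l$ \emph{occurs}
if $q_{jl}\neq0$. Then $\sigma$ is the least $a_j+a_l$, and $\sigma'$ is the
greatest $b_j+b_l$, over the products that occur.

Suppose first that $Y$ is rational. Then $s_j$ has $b_j-a_j$ zeros away from
the two marked points, so $B\geq A$ and $\sigma'\geq\sigma$. If
$\sigma'=\sigma$, every product that occurs has $b_j=a_j$, $b_l=a_l$ and
$a_j+a_l=\sigma$. In a coordinate with zero $P_Y$ and pole $P'_Y$, the
sections involved are monomials. So the two initial forms have the same
coefficients, and $\theta'=\theta$. The passage is a rise.

Now let $Y=E_i$, and write $\tau:=\tau_i$. Here $s_j$ has $b_j-a_j+1$ zeros
away from $0$ and $\tau$. Call $s_j$ \emph{exceptional} if it has none.
Since $\tau$ is not torsion, at most one $s_j$ is exceptional. If there is
one, call it $s_e$ and set $m:=a_e$, so that $b_e=m-1$. All other sections
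have $b_j\geq a_j$. Define $z\in E(\Omega)$ by
$$\L_Y|_Y\cong\O\bigl((i-1)[0]+(d-i)[\tau]+[z]\bigr).$$
If $b_j=a_j$, the remaining zero of $s_j$ is $z+a_j\tau$, and this point is
neither $0$ nor $\tau$. If $s_e$ exists, then $z=(1-m)\tau$.

We first compare $A$ and $B$. If there is no exceptional section, then
$B\geq A$. Suppose $s_e$ exists. If $m=b_l$ for some $l$, then $l\neq e$ and
$a_l\leq m-1$. Matching $a_e$ with $b_l$ and $a_l$ with $b_e$, we again get
$B\geq A$. If $m\notin B$, then $B$ is obtained by lowering $m$ from the set
$A':=(B\smallsetminus\{m-1\})\cup\{m\}$, and $A'\geq A$.

The initial form at $P_Y$ has at least two terms, and they are disjoint, so
one of them does not involve an exceptional section. Hence
$\sigma'\geq\sigma$. If $\sigma'>\sigma$, the passage is a strict move.

Assume $\sigma'=\sigma$. Every product that occurs and does not involve an
exceptional section then has $b_j=a_j$, $b_l=a_l$ and $a_j+a_l=\sigma$, so
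it gives a term of both initial forms. Let $\M$ be the nonempty set of these
terms, and fix $N\in\M$. Scale both initial forms so that $N$ has
coefficient $1$. If $M\in\M$ has coefficient $\gamma_M$ at $P_Y$, then by
the definition of $f_{M/N}$ it has coefficient $\gamma_Mf_{M/N}(z,\tau)$ at
$P'_Y$. The initial form at $P'_Y$ has at most one further term. Such a term
involves $s_e$, so it is the pair $\{m-1,\sigma+1-m\}$ in $B$. With $F$ as
in Lemma \ref{lem:indep}, equation \eqref{eq:sum} shows that the coefficient
of this term is $-F(z,\tau)$, and that
\begin{equation}\label{eq:F}
F(z,\tau)=0\quad\text{if there is no further term.}
\end{equation}

Let $\gamma$ be the collection of all coefficients at $P_Y$. Then
$k_{i-1}(\gamma)$ has transcendence degree $\theta$ over $k_{i-1}$, and all
coefficients at $P'_Y$ lie in $k_i(\gamma,z)$. The point $z$ is algebraic
over $k_i(\gamma)$. If $s_e$ exists, this is because $z=(1-m)\tau$.
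Otherwise it follows from \eqref{eq:F} and Lemma \ref{lem:indep}(1). Thus
$\theta'$ is at most the transcendence degree of $k_i(\gamma)$ over $k_i$,
and in particular $\theta'\leq\theta$. When $B\geq A$, we have a rise.

It remains to check condition (2) of Definition \ref{defn:moves} when $s_e$
exists. Suppose $\sigma+1-m\notin B\cup\{m\}$. Then there is no further
term, and $\sigma\neq2m-1$. The entries of the pairs in $\M$ have the form
$a_j=b_j$ with $j\neq e$, so they differ from $a_e=m$ and from $b_e=m-1$. By
\eqref{eq:F} and Lemma \ref{lem:indep}(2), the point $\tau$ is a zero of a
nonzero function defined over $k(\gamma)$. So $k_i(\gamma)$ is algebraic
over $k_{i-1}(\gamma)$. Since $k_i$ has transcendence degree $1$ over
$k_{i-1}$, we get $\theta'\leq\theta-1$, and the passage is strict.
\end{proof}

At the right point of $E_g$, every element of $B$ is at most $d-g$. The
lemmas of this section therefore give:

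\begin{prop}\label{prop:chain}
The state at $P$ of any point of $\widetilde R$ is the beginning of a finite
sequence of moves that ends at a state $(B,\sigma',\theta')$ with
$B\subset\Z_{\leq\delta}$.
\end{prop}

\section{The dimension of the space of relations}

\begin{thm}\label{main}
If $C$ is a general curve of genus $g$, then
$$\dim R^r_d(C)\leq\eps=(r-1)(d-g)-\binom r2-1.$$
In particular $R^r_d(C)$ is empty if $\eps<0$.
\end{thm}

In view of Propositions \ref{prop:cut} and \ref{prop:chain}, what remains is
to bound the number of strict rises in a sequence of moves. The next three
lemmas do this, and they involve no geometry. We consider integer-valued
functions $\Phi(A,\sigma)$, where $A$ is a set of $r+1$ integers, and the
following two properties:
\begin{itemize}
\item[$(\mathrm I_\sigma)$]
$\Phi(A,\sigma)-\Phi(A,\sigma-1)\geq\max(0,n_\sigma(A)-1)$ for all $A$.
\item[$(\mathrm L_\sigma)$] Whenever $B$ is obtained from $A$ by lowering
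$m$, the difference $\Phi(A,\sigma)-\Phi(B,\sigma)$ is $0$ or $1$, and it is
$0$ if $\sigma+1-m\in A\cup B$.
\end{itemize}
Property $(\mathrm L_\sigma)$ implies that
$\Phi(A,\sigma)\geq\Phi(B,\sigma)$ whenever $A\geq B$.

Simply counting pairs in $A$ does not give such a function, because some
integers may fail to be sums of two elements of $A$. We remedy this by
completing $A$. If $A=\{a_0<\dots<a_r\}$, set
\begin{gather*}
A^+:=\{\min(a_j,j)\mid 0\leq j\leq r\}\cup\{r+1,r+2,\dots\},\\
w(A):=\sum_{j=0}^r\max(0,j-a_j),\\
\Phi^+(A,\sigma):=\sum_{\nu\leq\sigma}n_\nu(A^+)-w(A)-\sigma-1.
\end{gather*}
If $a_j>j$, then $A^+$ contains every integer that is at least $j$. Hence
$A\subset A^+$. Note also that $\Phi^+(A,\sigma)$ depends on $A$ only
through the numbers $\min(a_j,j)$.

\begin{lemma}\label{lem:plus}
The function $\Phi^+$ satisfies $(\mathrm I_\sigma)$ for $\sigma\geq0$, and
$(\mathrm L_\sigma)$ for all $\sigma$. For $\sigma\geq0$ we have
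$\Phi^+(A,\sigma)\leq\lfloor\sigma^2/4\rfloor$. If $A\subset\Z_{\geq0}$,
then $\Phi^+(A,-1)=0$.
\end{lemma}

\begin{proof}
Let $\sigma\geq0$ and let $u$ be large. The interval $[-u,\sigma+u]$
contains $\sigma+2u+1$ integers, and $\sigma+u+1$ of them lie in $A^+$. This
is more than half, so $A^+$ meets its image under $a\mapsto\sigma-a$. Thus
$n_\sigma(A^+)\geq1$. Also $n_\sigma(A^+)\geq n_\sigma(A)$, and
$(\mathrm I_\sigma)$ follows.

Let $B$ be obtained from $A$ by lowering $m=a_j$. If $m>j$, then $A^+$ and
$w(A)$ are unchanged. Otherwise $w(B)=w(A)+1$, and $B^+$ is obtained from
$A^+$ by lowering $m$. A pair $\{m,c\}$ with $c\neq m$ passes from having
sum greater than $\sigma$ to having sum at most $\sigma$ exactly when
$c=\sigma+1-m$. The pair $\{m,m\}$ does so exactly when $\sigma+1-m$ is $m$
or $m-1$. So the number of pairs with sum at most $\sigma$ increases by $1$
if $\sigma+1-m\in A^+\cup B^+$, and is unchanged otherwise. Since
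$A\cup B\subset A^+\cup B^+$, this gives $(\mathrm L_\sigma)$.

If $A\subset\Z_{\geq0}$, then $A^+=\Z_{\geq0}$ and $w(A)=0$. So
$\Phi^+(A,-1)=0$, and for $\sigma\geq0$ we have
$\Phi^+(A,\sigma)=\sum_{\nu=0}^\sigma\lfloor\nu/2\rfloor
=\lfloor\sigma^2/4\rfloor$. The bound for general $A$ follows by
monotonicity.
\end{proof}

\begin{lemma}\label{lem:phi}
Assume $\delta\geq1$. There is a function $\Phi(A,\sigma)$, defined for
$-1\leq\sigma\leq2\delta$, that satisfies $(\mathrm I_\sigma)$ and
$(\mathrm L_\sigma)$ for $0\leq\sigma\leq2\delta$, and such that
$$\Phi(A,-1)=0\ \text{ if }A\subset\Z_{\geq0},\qquad
\Phi(A,2\delta)=\eps+1\ \text{ if }A\subset\Z_{\leq\delta}.$$
\end{lemma}

\begin{proof}
Set $A^*:=\{\delta-a\mid a\in A\}$ and
$$\Phi^-(A,\sigma):=\eps+1-\Phi^+(A^*,2\delta-1-\sigma).$$
Since $n_\sigma(A)=n_{2\delta-\sigma}(A^*)$, the function $\Phi^-$ satisfies
$(\mathrm I_\sigma)$ for $\sigma\leq2\delta$. If $B$ is obtained from $A$ by
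lowering $m$, then $A^*$ is obtained from $B^*$ by lowering
$m^*:=\delta+1-m$, and
$$(2\delta-1-\sigma)+1-m^*=\delta-(\sigma+1-m).$$
So $\Phi^-$ satisfies $(\mathrm L_\sigma)$. It also takes the required value
at $\sigma=2\delta$. We will use $\Phi^+$ for small $\sigma$ and $\Phi^-$
for large $\sigma$. To preserve $(\mathrm I_\sigma)$, we must check at each
junction that the formula we leave is at most the formula we enter.

Suppose first that $\delta\leq r$, and put $s:=r-\delta$. Define
$\Phi:=\Phi^+$ for $\sigma\leq\delta$, and $\Phi:=\Phi^-$ for
$\sigma>\delta$. We need $\Phi^+(A,\delta)\leq\Phi^-(A,\delta)$. Let
$\bar A$ consist of the strictly increasing numbers
$$\bar a_j:=\max\bigl(j-s,\min(j,a_j)\bigr).$$
Then $\min(a_j,j)\leq\bar a_j\leq\max(a_j,j-s)$. Now $\Phi^+$ depends only
on the $\min(a_j,j)$, and $\Phi^-$ only on the $\max(a_j,j-s)$. By
monotonicity,
$$\Phi^+(A,\delta)\leq\Phi^+(\bar A,\delta),\qquad
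\Phi^-(\bar A,\delta)\leq\Phi^-(A,\delta).$$
So we may assume that $j-s\leq a_j\leq j$ for all $j$. The same then holds
for $A^*$, and $w(A)+w(A^*)=(r+1)s$. A pair in $A^+$ or $(A^*)^+$ with an
entry greater than $r$ has sum at least $r+1-s=\delta+1$. Thus
$\Phi^+(A,\delta)$ counts the pairs in $A$ with sum at most $\delta$, while
$\Phi^+(A^*,\delta-1)$ counts those with sum greater than $\delta$. Using
\eqref{eq:eps},
$$\Phi^+(A,\delta)+\Phi^+(A^*,\delta-1)
=\binom{r+2}2-(r+1)s-(2\delta+1)=\eps+1.$$
This says that $\Phi^+(A,\delta)=\Phi^-(A,\delta)$, as desired.

Now suppose that $\delta>r$. Set $\mu_\nu:=\lfloor r/2\rfloor+1$ for $\nu$
even, and $\mu_\nu:=\lfloor(r+1)/2\rfloor$ for $\nu$ odd. Pairs with the
same sum are disjoint, so $n_\nu(A)\leq\mu_\nu$. Also $\mu_\nu\geq1$ and
$\mu_\nu+\mu_{\nu+1}=r+1$. Define
$$\Phi(A,\sigma):=\begin{cases}
\Phi^+(A,\sigma)&\text{if }\sigma\leq r,\\
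\lfloor r^2/4\rfloor+\sum_{\nu=r+1}^\sigma(\mu_\nu-1)
&\text{if }r<\sigma\leq2\delta-r,\\
\Phi^-(A,\sigma)&\text{if }\sigma>2\delta-r.
\end{cases}$$
The middle formula clearly has both properties. At the first junction,
$\Phi^+(A,r)\leq\lfloor r^2/4\rfloor$ by Lemma \ref{lem:plus}. At the
second, the same lemma gives
$$\Phi^-(A,2\delta-r)\geq\eps+1-\lfloor(r-1)^2/4\rfloor
=\lfloor r^2/4\rfloor+(\delta-r)(r-1),$$
where we used $\lfloor r^2/4\rfloor+\lfloor(r-1)^2/4\rfloor=\binom r2$. The
right-hand side is the value of the middle formula at $\sigma=2\delta-r$.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose a sequence of moves begins at a state whose set lies in
$\Z_{\geq0}$, and ends at a state whose set lies in $\Z_{\leq\delta}$. If it
contains $f\geq0$ strict rises, then $f\leq\eps$.
\end{lemma}

\begin{proof}
The integer $\sigma$ never decreases. It is at least $2$ in the first state,
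since $n_\sigma(A)\geq2$, and at most $2\delta$ in the last. So
$\delta\geq1$, and the function $\Phi$ of Lemma \ref{lem:phi} is defined on
all the states. We follow the quantity $\Phi(A,\sigma)-\theta$.

Consider a move from $(A,\sigma,\theta)$ to $(B,\sigma',\theta')$. If
$\sigma'>\sigma$, the properties $(\mathrm I)$ give
$$\Phi(B,\sigma')\geq\Phi(B,\sigma)+n_{\sigma'}(B)-1
\geq\Phi(B,\sigma)+\theta'+1.$$
It follows, whether or not $\sigma'>\sigma$, that
$$\Phi(B,\sigma')-\theta'\geq\Phi(B,\sigma)-\theta,$$
with strict inequality if the move is strict. For a rise we have
$\Phi(B,\sigma)\geq\Phi(A,\sigma)$. For a drop, $(\mathrm L_\sigma)$ gives
$\Phi(B,\sigma)\geq\Phi(A,\sigma)-1$, and it gives
$\Phi(B,\sigma)\geq\Phi(A,\sigma)$ if the drop is not strict. So our
quantity never decreases, and it increases at every strict rise.

In the first state, $\Phi(A,\sigma)\geq\Phi(A,-1)+n_\sigma(A)-1\geq\theta+1$,
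so the quantity is at least $1$. In the last state it is at most
$\Phi(A,2\delta)=\eps+1$. Hence $f\leq\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By semicontinuity and the irreducibility of the moduli space of pointed
curves, it suffices to treat one smooth curve over an algebraically closed
extension of $k$. Take the curve $C$ of Section \ref{sec:lls}, and suppose
$R^r_d(C)$ is nonempty of dimension $f$. Proposition \ref{prop:cut} gives a
sequence of $f$ strict rises, and Proposition \ref{prop:chain} extends it to
a sequence to which Lemma \ref{lem:count} applies. Thus $f\leq\eps$.
\end{proof}

\section{Curves on quadrics}

Let $Q\subset\IP^r$ be a smooth quadric. A map $C\to Q$ is
\emph{nondegenerate} if its image lies in no hyperplane of $\IP^r$.

\begin{thm}\label{thm:maps}
Let $C$ be a general curve of genus $g$. The scheme of nondegenerate maps
$C\to Q$ of degree $d$ is either empty or a local complete intersection of
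pure dimension $(r-1)(d-g+1)$. It is empty if $d\leq g+r/2$.

If $k$ has characteristic $0$ and $r\geq4$, then it is nonempty if and only
if $\rho\geq0$ and $d>g+r/2$.
\end{thm}

\begin{proof}
A nondegenerate map $\varphi$ determines the line bundle
$L=\varphi^*\O(1)$, and the equation of $Q$ pulls back to a relation of rank
$r+1$ on $L$. This gives a point of $R^r_d(C)$. The relation determines the
linear series, so two maps giving the same point differ by a projective
automorphism of $Q$. These automorphisms form a group of dimension
$\binom{r+1}2$. By Theorem \ref{main}, the scheme of nondegenerate maps has
dimension at most
$$\eps+\binom{r+1}2=(r-1)(d-g+1)=\chi(\varphi^*T_Q).$$
On the other hand, near $\varphi$ it is defined by $h^1(\varphi^*T_Q)$
equations in a smooth scheme of dimension $h^0(\varphi^*T_Q)$
\cite[Chapter II, \S1]{ko}. The first assertion follows. The second holds
because $\eps=(r-1)(d-g-r/2)-1$.

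The condition $\rho\geq0$ is necessary by the Brill--Noether theorem. Lian
\cite[Theorem 1.1]{li} proves that in characteristic $0$, if $r\geq4$,
$\rho\geq0$ and $d\geq g+\lfloor r/2\rfloor+1$, then a general curve has a
nondegenerate map of degree $d$ to $Q$. This gives the last assertion.
\end{proof}

Theorem \ref{main} also controls singular quadrics. Suppose $d\leq g+r$, and
let $U\subseteq\Pic^d(C)$ be the locus where $h^0(L)=r+1$. For $j\geq1$, let
$\Sigma_j\subseteq U$ be the locus where the kernel of
$S^2H^0(L)\to H^0(L^2)$ has dimension at least $j$.

\begin{cor}\label{cor:smrc}
Let $C$ be general and $d\leq g+r$. Then $\dim\Sigma_j\leq\eps+1-j$ for all
$j\geq1$. If $\binom{r+2}2\leq2d-g+1$, then $\Sigma_1$ is either empty or of
pure dimension
$$\rho-1-\left(2d-g+1-\binom{r+2}2\right).$$
\end{cor}

\begin{proof}
The fiber of $R^r_d(C)$ over a point of $\Sigma_j$ is a projective space of
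dimension at least $j-1$, which gives the first statement. If $\Sigma_1$ is
nonempty, then $\eps\geq0$, so $d>g$ and $h^0(L^2)=2d-g+1$ for all $L$.
Every component of $U$ has dimension at least $\rho$, and $\Sigma_1$ is the
degeneracy locus of a map between bundles of ranks $\binom{r+2}2$ and
$2d-g+1$. By \eqref{eq:eps}, its components have dimension at least $\eps$.
\end{proof}

Aprodu and Farkas state their conjecture \cite[Conjecture 5.4]{af} for
$0\leq\rho<r-2$. In that range $d\leq g+r$, and every $\mathfrak g^r_d$ on a
general curve is complete. So Corollary \ref{cor:smrc} gives the conjectured
dimension for quadrics whenever the multiplication map is expected to be
injective. In characteristic $0$ and for $r\geq4$, Theorem \ref{thm:maps}
shows moreover that the locus is nonempty exactly when this dimension is
nonnegative.

\section{Examples and further discussion}\label{sec:examples}

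We begin with an infinite family within the range of Aprodu and Farkas in
which the degeneracy locus has positive dimension.

\begin{ex}
Work in characteristic $0$. Let $s\geq2$ and $s\leq\rho\leq2s-2$, and take
$$r=2s+1,\qquad g=2s(s+1)+\rho,\qquad d=g+s+1.$$
Then $\rho<r-2$, $\binom{r+2}2\leq2d-g+1$ and $\eps=s-1$. On a general
curve, the series $\mathfrak g^r_d$ whose image lies on a quadric form a
nonempty locus of pure dimension $s-1$.
\end{ex}

Since the Grassmannian $G(2,4)$ is a quadric, Theorem \ref{thm:maps} also
applies to vector bundles of rank two.

\begin{ex}
On a general curve, consider pairs $(\mathcal F,W)$, where $\mathcal F$ has
rank $2$ and degree $d$, and $W\subseteq H^0(\mathcal F)$ is a generating
subspace of dimension $4$. Assume that no line subbundle has two independent
sections in $W$. Then the kernel of $\wedge^2W\to H^0(\det\mathcal F)$
contains no nonzero decomposable vector, so it has dimension $0$ or $1$. In
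the first case we get a nondegenerate map to $G(2,4)\subset\IP^5$, and in
the second a nondegenerate map to a smooth hyperplane section. Hence the two
kinds of pairs form families which, if nonempty, have pure dimensions
$4(d-g)-11$ and $3(d-g)-7$ respectively. Neither kind exists for
$d\leq g+2$.
\end{ex}

The hypotheses of Theorem \ref{thm:maps} cannot be dropped.

\begin{ex}
Let $r\geq3$ and $d=g+r$. The maps of degree $d$ from $C$ onto a fixed line
in $Q$ form a family of dimension $g+2r+1$. For large $g$ this exceeds
$(r-1)(d-g+1)=r^2-1$, so nondegeneracy is needed.

Nor is it enough for $C$ to satisfy the Petri condition. For
$(g,r,d)=(10,4,12)$ we have $\eps=-1$. But the curves of genus $10$ on K3
surfaces, which include Petri curves, have a $\mathfrak g^4_{12}$ lying on a
quadric \cite{fp}. In our proof the additional generality enters through
Lemma \ref{lem:indep}(2), which uses that the points $\tau_i$ are
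algebraically independent and not merely nontorsion.
\end{ex}

Two natural questions are not settled by our method. The first is the
analogue of the Gieseker--Petri theorem: does $H^1(\varphi^*T_Q)$ vanish for
every nondegenerate map from a general curve? The second is the strong
maximal rank conjecture when $\binom{r+2}2>2d-g+1$. There Corollary
\ref{cor:smrc} shows that the locus where the multiplication map has corank
$j$ has codimension at least $j$, which is weaker than the conjecture. A
sharp bound would require following a whole linear space of relations along
the chain, where we have followed a single one.

\end{document}
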